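\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\qed}{\hfill\vrule height5pt width5pt\medskip}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cp}{\operatorname{cap}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Instability of interfaces in two-dimensional quantum lattice
systems at low temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

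\begin{abstract}
We take a finite range classical spin system on $\Z^2$ with finitely many
ground states, each minimizing every term of the interaction, and add an
arbitrary small periodic quantum perturbation of finite range. We prove that
at all sufficiently low positive temperatures every KMS state is a convex
combination of finitely many periodic phases. Hence no boundary condition
produces a stable interface. The perturbation needs no symmetry or positivity
property, and its allowed size does not depend on the temperature. This is a
quantum version of the Dobrushin--Shlosman theorem. In particular, a small
quantum perturbation cannot stabilize an interface in the two-dimensional
Ising model. The conclusion fails at zero temperature and in three dimensions.
\end{abstract}

\section{Introduction}

Whether two phases can coexist along a localized interface depends on the
dimension. At low temperatures the Ising model has Gibbs states with a rigid
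interface in three dimensions \cite{Dob}, while in two dimensions the same
boundary conditions give a mixture of the pure phases \cite{Gal}. Aizenman
\cite{Aiz} and Higuchi \cite{Hig} went further and showed that \emph{every}
Gibbs state of the planar Ising model is such a mixture. Their theorem has
since been made quantitative and extended to Potts models \cite{CV,CDIV}.
For general two-dimensional classical systems with finitely many ground
states, Dobrushin and Shlosman \cite{DS} showed that all low temperature Gibbs
states are periodic. This complements Zahradn\'{\i}k's classification of the
periodic states \cite{Zah}; see also \cite{LM} for the case of a single phase.

Much less is known for quantum systems. The Peierls argument \cite{Gin,Ken}
and the Pirogov--Sinai theory \cite{BKU,DFF} extend to small quantum
perturbations of classical models, and so does the rigidity of interfaces in
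three dimensions \cite{BCF}. These works construct states from particular
boundary conditions. They do not show that there are no other states, even
periodic ones, as is pointed out in \cite{FRU}. The question is a real one,
since quantum fluctuations can act on an interface in either direction. They
select localized diagonal interfaces among the ground states of the XXZ
ferromagnet (see \cite{MN}), and they delocalize the interface of the
antiferromagnetic XXZ chain, as Datta and Kennedy proved \cite{DK}. The latter
authors stated the expectation that no quantum perturbation stabilizes the
$10$ interface of the two-dimensional Ising model at low temperatures, and
noted that they knew of no proof.

In this paper we prove this, for interfaces of any shape and for a general
class of models, by determining all the KMS states. They are the convex
combinations of finitely many periodic phases, at most one for each classical
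ground state. The result covers the ferromagnetic and antiferromagnetic XXZ
and XYZ models with large Ising anisotropy, and the Ising and Potts models in a
weak transverse field. It holds at every point of the phase diagram near the
classical model, and down to arbitrarily low positive temperatures. We do not
estimate the size of the fluctuations of the interface.

There are two obstacles to adapting the classical arguments. A KMS state
cannot be conditioned on the position of its contours, and the weights in its
path expansion are complex. We compare a state with its translates by rotating
the concentric rings of a large square through one lattice step. This changes
the Hamiltonian only along a few lines, which we call the seam. A box of side
$L$ contains an amount of interface of order $L$, so a typical seam meets
interfaces in a bounded number of places. We locate these places by a sequence
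of weak measurements whose total cost in energy is bounded. Each outcome
defines a new Hamiltonian in which the interfaces are kept away from the rest
of the seam. For this Hamiltonian, the free energy costs of the clockwise and
counterclockwise rotations cancel, except near the located places. It follows
that a KMS state cannot be disjoint from both of its neighboring translates.

Several ingredients have well known antecedents. Deducing invariance from a
bounded cost goes back to \cite{Ara,BLP}, and the use of two opposite
deformations to \cite{FP}. Low temperature surgery is the method of \cite{DS}.
We use H\"older's inequality in imaginary time and exponential localization in
the spirit of \cite{FL}, and a version of disagreement percolation \cite{vdB}
for complex weights. The weak measurements give a positive temperature
analog of the IMS localization formula \cite{Sim}. The free energy bounds of
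Section \ref{contours} are of the kind found in \cite{Zah,BKU}. We prove them
directly, and no cluster expansion is assumed.

The plan of the paper is the following. Section \ref{model} states the
theorem. Section \ref{contours} bounds the free energy of a finite region.
In Section \ref{frames} we show that a boundary which is mostly in one phase
determines the state inside it, and in Section \ref{amount} we bound the
amount of interface in a box. Translation invariance is proved in Section
\ref{moving}, and the classification is completed in Section \ref{phases}.

\section{The model and its KMS states}
\label{model}

Each site of $\Z^2$ carries a Hilbert space with an orthonormal basis indexed
by a finite set $\cS\supset\{1,\dots,q\}$. We call $1,\dots,q$ the
\emph{labels}, and identify functions of the spin configuration $\s$ with
diagonal operators. Distances are in the supremum norm, sites at distance one
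are adjacent, and $B_r(X)$ is the set of sites within distance $r$ of $X$.
A \emph{line} is a horizontal, vertical or diagonal lattice line, and a
plaquette is a $2\times2$ square of sites. The Hamiltonian is
\be
H=\sum_p h_p,\qquad h_p=u_p+v_p ,
\ee
where $u_p$ and $v_p$ are the translates to the plaquette $p$ of fixed
self-adjoint operators $u$ and $v$. The classical part $u$ is diagonal, and we
assume:
\begin{itemize}
\item[(A)] $u\ge0$, and the configurations with $u_p(\s)=0$ for all $p$ are
exactly the constant configurations $\s\equiv1,\dots,\s\equiv q$.
\end{itemize}
Periodic finite range interactions and periodic ground states are brought to
this form by grouping sites into large cells. Thus (A) says that the classical
interaction is an $m$-potential with finitely many ground states \cite{HS}.
This is the usual sufficient condition for the Peierls condition. We do not
treat the Peierls condition in its full generality.

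\begin{theorem}\label{main}
There are $\eps_0>0$ and $\beta_0<\infty$, depending only on $u$, such that the
following holds if $\|v\|\le\eps_0$ and $\beta_0\le\beta<\infty$. There are a
nonempty set $I$ of labels and translation invariant states $\omega_i$,
$i\in I$, with $\omega_i(\s_0\ne i)\le1/10$, such that the $\beta$-KMS states
of $H$ are exactly the convex combinations of the $\omega_i$.
\end{theorem}

In particular every KMS state is translation invariant, and the $\omega_i$
are the extremal ones. Small classical fields may be included in $v$. If $u$ is
the Ising ferromagnet or antiferromagnet and $H$ commutes with the global spin
flip, there are exactly two extremal KMS states. The theorem is false for
ground states, already when $v=0$, and in three dimensions \cite{Dob,BCF}.

We recall some standard facts \cite{BR}. The KMS states form a nonempty compact
convex set, they are faithful, and distinct extremal ones are disjoint. A
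translation invariant state that minimizes the free energy per site is KMS.
So is any limit of Gibbs states whose Hamiltonians agree with $H$ on regions
increasing to $\Z^2$. Thus Theorem \ref{main} describes the limits obtained
from all boundary conditions.

Let $H(\Lambda)$ be the sum of the terms that meet the finite set $\Lambda$.
Let $S$ denote entropy, and put
\[
g_{\Lambda'}(\psi)=\psi(H(\Lambda))-\beta^{-1}
\bigl[S(\psi_{\Lambda'})-S(\psi_{\Lambda'\setminus\Lambda})\bigr].
\]
By strong subadditivity this increases to a limit $g(\psi)$ as
$\Lambda'\uparrow\Z^2$. A KMS state $\omega$ is \emph{locally stable}
\cite{AS}: $g(\omega)\le g(\psi)$ for every state $\psi$ that agrees with
$\omega$ outside $\Lambda$.

By a \emph{Gibbs state in $\Lambda$} we mean a density matrix
$\rho=e^{-\beta G}/Z$ on a finite set $\Lambda'\supset B_1(\Lambda)$, where
$G=H(\Lambda)+K$ and $K$ is any self-adjoint operator acting in
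$\Lambda'\setminus\Lambda$. We assume nothing about the size or locality
of $K$.

\begin{lemma}\label{finite}
For each finite $\Lambda$, every KMS state $\omega$ is a limit of Gibbs states
in $\Lambda$.
\end{lemma}

\pf Fix $\Lambda'$. Since $\omega$ is faithful, the convex function
$\log Z+\beta\omega(K)$ of $K$ has a minimum. At the minimum $\rho=\omega$ on
$\Lambda'\setminus\Lambda$, so the relative entropy is
$S(\omega_{\Lambda'}|\rho)=\beta[g_{\Lambda'}(\omega)-g_{\Lambda'}(\rho)]$.
Let $\Lambda'\uparrow\Z^2$ along a sequence for which $\rho$ converges to a
state $\psi$. By monotonicity and local stability,
$\liminf g_{\Lambda'}(\rho)\ge g(\psi)\ge g(\omega)$. So the relative entropy
tends to zero, and $\psi=\omega$. \qed

The proof uses small parameters $\kappa,\delta,1/\tau_0,\eps$, chosen in this
order. Each is small in terms of the preceding ones and of three constants
$a,M,\theta_1$, which depend only on $u$ and are fixed in Section \ref{moving}.
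We subtract a constant from $v$ so that the free energy per site is zero. This
constant is at most $\|v\|+\beta^{-1}\log|\cS|$ in absolute value, so by the
choice of $\eps_0$ and $\beta_0$ we may assume
\be
\|v\|\le\eps,\qquad \beta^{-1}\log|\cS|\le\eps,\qquad
\beta=n\tau,\quad n\ge4,\quad \tau_0\le\tau\le2\tau_0 ,
\ee
with $n$ an integer. In the next two sections $c$ and $C$ are positive
constants that depend only on $u$ and may change from line to line.

\section{Contours and the free energy of a finite region}
\label{contours}

We need to treat $H$ together with some deformations of it. Let $\zeta$ be a
permutation of $\Z^2$ that moves finitely many sites, each by distance at most
one. Suppose that it acts as a translation on every plaquette which avoids a
set $\Sigma$, the \emph{seam}, made up of at most six lines. Let $U$ be the
unitary that carries each site $y$ to $\zeta(y)$, and set
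\be
H^s=(1-s)H+s\,UHU^*,\qquad 0\le s\le1 .
\ee
The \emph{terms} of $H^s$ are $(1-s)h_p$ and $sUh_pU^*$. Each has a classical
and a quantum part, and a support of diameter at most 3. For a finite set $D$,
let $H^s_D$ be the sum of the terms supported in $D$, and $H^s(D)$ the sum of
those that meet $D$. The free energy of a state $\vp$ in $D$ is
\be
F_D(\vp)=\vp(H^s_D)-\beta^{-1}S(\vp_D).
\ee
We write $\partial D$ for the sites of $D$ adjacent to its complement, and
$m_j(D)$ for the number of sites in $D$ whose spin is not $j$.

The \emph{hull} of a finite connected set $\gamma$ is the complement of the
infinite component of $\gamma^c$. The \emph{outer boundary} consists of the
points outside the hull that are adjacent to it; they are adjacent to
$\gamma$. We use these notions also in $\Z^2\times\Z_n$, where distinct points
are adjacent if each coordinate differs by at most one. The following argument
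is Tim\'ar's \cite{Tim}.

\begin{lemma}\label{top}
In both graphs the outer boundary of $\gamma$ is connected.
\end{lemma}

\pf Suppose it splits into two parts that are not adjacent. Color the edges
joining the hull to the first part. Every triangle has an even number of
colored edges, and so does a loop around $\Z_n$ far from $\gamma$. These
generate all cycles modulo two. But the hull and its complement are connected,
so some cycle enters the hull once, from the first part, and leaves it to the
second. This cycle has exactly one colored edge. \qed

By (A) and compactness, $\s$ equals a single label on any prescribed ball once
the $u_p$ vanish on a sufficiently large concentric ball. One of $s$ and $1-s$
is at least $1/2$. So there is an $\ell_1$ such that, whenever $\s$ is not a
single label on a plaquette $p$, some term of $H^s$ supported in
$B_{\ell_1}(p)$ has classical part at least $c$. Put $\ell_0=\ell_1+10$ and
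$B(y)=B_{\ell_0}(y)$. We call $y$ \emph{correct} if $\s$ is a single label on
$B(y)$. A \emph{contour} is a connected component of the set of incorrect
sites. If $p\subset B(y)$, then $y$, $p$ and the support of the term just found
lie in the same contour. This gives:
\begin{itemize}
\item[(E)] If $W$ is a set of incorrect sites, the terms supported in
$B_{2\ell_0}(W)$ and in a contour meeting $W$ have total classical energy at
least $c|W|$.
\end{itemize}
Suppose that $\s=i$ outside a finite set. By Lemma \ref{top}, the outer
boundary of each contour carries a single label, its \emph{exterior label}.
Hulls are nested or disjoint. A site that is incorrect or has spin different
from $i$ lies in the hull of an outermost contour, whose exterior label is $i$.
The hull of $\gamma$ has at most $|\gamma|^2$ sites, and at most $|\gamma|$ on
any line. There are at most $C^\ell$ connected sets of $\ell$ sites whose hull
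contains a given site, even if the spins on and next to them are specified.

For a finite volume Hamiltonian $G$ let $F(\vp)=\vp(G)-\beta^{-1}S(\vp)$. For a
set $E$ of configurations we define, with the Schatten $n$-norm,
\be
\cp(E)=\|1_E\,e^{-\tau G}\|_n\big/\|e^{-\tau G}\|_n .
\ee
This set function is monotone and subadditive, and equals one on the set of all
configurations. By H\"older's inequality it bounds the probability of $E$ in
the Gibbs state. It will take the place of probability in the Peierls argument.

\begin{lemma}\label{agmon}
Let $X$ be real and diagonal. Let $G=G'+\sum_t v_t$, where $G'$ commutes with
$X$ and the $v_t$ are quantum parts of terms of $H^s$. (All operators may be
compressed to the range of a diagonal projection.) Let $\osc_tX$ be the largest
change in $X$ caused by changing spins in the support of $v_t$, and suppose
that it is at most $C$. Then, with $\eps'=C\eps\tau e^{C\tau}$,
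\be\label{cap}
\tau^{-1}\log\cp(E)\le \min_\vp F(\vp)-\min_\vp\,[F(\vp)-\vp(X)]-\min_E X
+\eps'\sum_t\osc_tX .
\ee
\end{lemma}

\pf The operator $A(y)=e^{yX}e^{-yG}$ satisfies $A'=(X-G-B(y))A$, where
$B(y)=\sum_t(e^{yX}v_te^{-yX}-v_t)$. For $0\le y\le\tau$ we have
$\|B(y)\|\le C\eps\sum_t(e^{\tau\osc_tX}-1)\le\eps'\sum_t\osc_tX$. Expand
$A(\tau)$ in powers of $B$ and apply H\"older's inequality to each term:
\[
\|e^{\tau X}e^{-\tau G}\|_n\le\|e^{-\tau(G-X)}\|_n
\exp\Bigl(\tau\eps'\sum_t\osc_tX\Bigr).
\]
By the variational principle, $\|e^{-\tau(G-X)}\|_n=\exp(-\tau\min[F-\vp(X)])$,
and likewise for $X=0$. Finally $1_E\le\exp(\tau X-\tau\min_EX)$. \qed

Since $\eps$ is chosen last, $\eps'$ is as small as we please.

We next decide which labels give phases. Add to $H$ the field
$\lambda\sum_y1(\s_y\ne j)$, and let $f_j(\lambda)$ be the free energy per
site. Let $\lambda_j$ be the least $\lambda\ge0$ for which some translation
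invariant minimizer $\psi_j$ has $\psi_j(\s_0\ne j)\le\kappa$. Comparison with
$\s\equiv j$ shows that at $\lambda=1$ this probability is at most $3\eps$.
So $\lambda_j$ exists, by compactness, and is at most one. The function $f_j$
is concave, vanishes at zero, and has slope at least $\kappa$ below
$\lambda_j$. Hence $f_j(\lambda_j)\ge\kappa\lambda_j$. We call $j$
\emph{stable} if $\lambda_j=0$, and let $I$ be the set of stable labels.

\begin{prop}\label{free}
For every finite $D$, every state $\vp$, every label $j$ and every $i\in I$,
\begin{align}
F_D(\psi_i)&\le C\kappa\bigl(|\partial D|+|D\cap B_2(\Sigma)|\bigr),
\label{upper}\\
F_D(\vp)&\ge-\lambda_j\,\vp\bigl(m_j(D)-\kappa|D|\bigr)
-C\vp\bigl(m_j(\partial D)\bigr)-C\kappa|\partial D|\qquad(s=0),
\label{field}\\
F_D(\vp)&\ge-C\kappa|\partial D| .\label{lower}
\end{align}
\end{prop}

\pf Let $\bar s$ be the entropy per site of a translation invariant state.
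Add the sites of $D$ in lexicographic order and use strong subadditivity. This
shows that the entropy of $D$ is at least $\bar s|D|$, and that its conditional
entropy given $D^c$ is at most $\bar s|D|$. In $\psi_j$ every term has
expectation $O(\kappa)$, and $Uh_pU^*$ has the same expectation as $h_p$ unless
$p$ meets $\Sigma$. This proves (\ref{upper}). Now apply the local stability of
$\psi_j$ in the field $\lambda_j$ to the state $\vp_D\otimes(\psi_j)_{D^c}$.
In that state the terms joining $D$ to $D^c$ contribute at most
$C\vp(m_j(\partial D))+C\kappa|\partial D|$. Since
$f_j(\lambda_j)\ge\kappa\lambda_j$, we obtain (\ref{field}).

It suffices to prove (\ref{lower}) for $s=0$, because $F_D$ is affine in $s$
and $|\partial\zeta^{-1}D|\le C|\partial D|$. Take $G=H^0_D$, and extend
configurations by the label 1 outside $D$. Here we regard the spins on
$B_1(\gamma)$ as part of the contour $\gamma$. To each $\s$ we assign a family
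$\Gamma$ of its contours, and we also write $\Gamma$ for their union.

Start with the contours whose hulls meet $\partial D$. Given the current
$\Gamma$, erase all other contours by filling the hull of each outermost one
with its exterior label. Let $D_j$ be the set of sites of $D\setminus\Gamma$
which then have spin $j$. Suppose that $m_j(D_j)>\kappa|D_j|/2$ in $\s$ for
some $j$. These sites lie in the hulls of the outermost erased contours in
$D_j$. So for some $\ell$ there are $m\ge\kappa|D_j|/(4\ell^4)$ such contours
of size $\ell$. Add them to $\Gamma$ and repeat. At every stage $\Gamma$
contains all contours that surround any of its members. The procedure stops
when $m_j(D_j)\le\kappa|D_j|/2$ for all $j$.

For given $j,\ell,m$, the number of possible additions in one step is at most
\[
(|D_j|C^\ell)^m/m!\le(4e\ell^4C^\ell/\kappa)^m .
\]
Give a contour the weight $e^{-\tau\kappa|\gamma|}$. For large $\tau$ the total
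weight of the possible additions is at most $1/2$, and that of the initial
families is at most $e^{|\partial D|}$. Summing over the possible final
families gives
\be\label{count}
\sum_\Gamma e^{-\tau\kappa|\Gamma|}\le2e^{|\partial D|}.
\ee

Let $E_\Gamma$ be the set of $\s$ whose final family is $\Gamma$. The family
determines the $D_j$ and the spins on $V=\partial D\cup(D\cap B_1(\Gamma))$.
We have $\partial D_j\subset V$, and the spins on $\partial D_j$ equal $j$.
Let $m_V$ count the sites of $V$ whose spin differs from this pattern, and put
\[
X=-C_1m_V-\sum_j\lambda_j\bigl(m_j(D_j)-\kappa|D_j|\bigr)
\]
with $C_1$ a large constant. A plaquette in $D$ that lies in no $D_j$ meets
$\Gamma$ and lies in $V$. By (E), the classical energy of the pattern on these
plaquettes is at least $(c|\Gamma|-C|\partial D|)_+$. Subadditivity of entropy
and (\ref{field}) for each $D_j$ give
\[
F_D(\vp)-\vp(X)\ge(c|\Gamma|-C|\partial D|)_+-C\kappa(|\Gamma|+|\partial D|)
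\ge2\kappa|\Gamma|-C\kappa|\partial D| .
\]
In the last step we multiplied the positive part by a suitable constant times
$\kappa$, which is less than one. On $E_\Gamma$ we have
$X\ge\frac\kappa2\sum_j\lambda_j|D_j|$, while
$\sum_t\osc_tX\le C|V|+C\sum_j\lambda_j|D_j|$. By Lemma \ref{agmon},
\[
\cp(E_\Gamma)\le\exp\tau\bigl(\min F_D-\kappa|\Gamma|+C\kappa|\partial D|\bigr).
\]
These capacities sum to at least one. Together with (\ref{count}) and
$\tau\kappa\ge1$, this proves (\ref{lower}). \qed

\section{The state inside a frame}
\label{frames}

We now consider Hamiltonians of the form
\be
G=P\bigl(H^s(R)+K\bigr)P\qquad\hbox{on the range of }P .
\ee
Here $R$ is finite, $K$ is self-adjoint, $P$ is a nonzero diagonal projection,
and both $K$ and $P$ act on finitely many sites outside $R$. Let
$R^+=B_3(R)\setminus R$. We say that $G$ is \emph{framed} at $x$, with label
$i\in I$ and radius $r\ge100\ell_0$, if $B_r(x)\subset R$ and, for all $d$ and
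all configurations in the range of $P$,
\be\label{frame}
|R^+\cap B_d(x)|\le Md,\qquad m_i\bigl(R^+\cap B_d(x)\bigr)\le\theta d .
\ee
The constant $\theta\in(0,1)$ is fixed in the next proof. It depends only on
$u$, and in particular not on $M$.

\begin{prop}\label{peierls}
Let $G$ be framed as above and let $S\subset B_{r/2}(x)$. Let $E_S$ be the
event that every $y\in S$ either is incorrect, or lies on the horizontal line
through $x$ and has $\s_y\ne i$. Then $\cp(E_S)\le\delta^{|S|}$.
\end{prop}

\pf For $\s\in E_S$, let $\bar\s$ equal $\s$ in $R$ and $i$ elsewhere. Let
$\Gamma$ be the union of the outermost contours of $\bar\s$ whose hulls meet
$S$. These hulls cover $S$. Let $W$ consist of $\Gamma$ and the sites of $S$
that are not on the horizontal line through $x$. All sites of $W$ are incorrect
for $\bar\s$. The hulls contain at most $|\Gamma|$ sites of the line, so
$|S|\le2|W|$. Let $D$ be the part of the hulls that lies in $R$, and let
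$V=R\cap B_{2\ell_0}(W)$. We fix $\Gamma$ and the pattern of spins on $V$, and
define $m_V$ as before.

If $D$ comes within distance 3 of $R^+$, then $|\Gamma|\ge r/4$, and the sites
of $R^+$ within distance 3 of $D$ lie in $B_{4|\Gamma|}(x)$. So there are at
most $4M|\Gamma|$ such sites, and at most $4\theta|\Gamma|$ of them have spin
different from $i$. The sites of $R\setminus D$ within distance 3 of $D$ belong
to $V$, and the pattern equals $i$ there. We also have
$|\partial D|+|D\cap B_2(\Sigma)|\le C(1+M)|\Gamma|$.

Given a state $\vp$ on the range of $P$, let
$\vp'=\vp_{D^c}\otimes(\psi_i)_D$. This is again a state on the range of $P$.
By (\ref{upper}) and the preceding remarks,
\[
\vp'(H^s(D))-\beta^{-1}S\bigl((\psi_i)_D\bigr)
\le C\vp(m_V)+C\bigl(\theta+(1+M)\kappa\bigr)|W| .
\]
Now consider the terms that (E) provides for $W$ and $\bar\s$, omitting those
whose classical part vanishes at $\bar\s$. They meet $D\cap V$, and all their
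sites in $R$ belong to $V$. As a function on the range of $P$, their total
classical energy is therefore at least $c|W|-Cm_V-C\theta|\Gamma|$. The other
classical parts are nonnegative. Applying (\ref{lower}) to $D\setminus V$ gives
\[
\vp(H^s(D))-\beta^{-1}S(\vp_D)
\ge c|W|-C\vp(m_V)-C\bigl(\theta+(1+M)\kappa\bigr)|W| .
\]
Choose $\theta$ small, and later $\kappa$ small in terms of $M$. The states
$\vp$ and $\vp'$ agree outside $D$, and
$S(\vp)\le S(\vp_{D^c})+S(\vp_D)$. Hence
\[
F(\vp)+C_1\vp(m_V)\ge F(\vp')+c|W|/2\ge\min F+c|W|/2 .
\]
By Lemma \ref{agmon} with $X=-C_1m_V$, the pattern has capacity at most
$e^{-c\tau|W|/4}$. For each $\Gamma$ there are at most $C^{|W|}$ patterns. With
$z=Ce^{-c\tau/4}$ we obtain
\[
\cp(E_S)\le z^{|S|/4}\sum_\Gamma z^{|\Gamma|/2}
\le z^{|S|/4}\exp\Bigl(|S|\sum_{\ell\ge1}C^\ell z^{\ell/2}\Bigr)
\le\delta^{|S|}
\]
when $\tau_0$ is large. \qed

\begin{prop}\label{mixing}
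Let $G^1$ and $G^2$ be built from the same $H^s$ and framed at $x$ with the
same label $i$ and radius $r$. Their sets $R$ and operators $K,P$ may differ.
If $A$ acts in $B_\ell(x)$, then their Gibbs states satisfy
\be
|\rho^1(A)-\rho^2(A)|\le C_\ell\|A\|\,e^{-r/4},
\ee
where $C_\ell$ depends only on $\ell$, $u$ and $\delta$.
\end{prop}

\pf We may assume $\ell\le r/4$. Put $\bG=G^1\otimes1+1\otimes G^2$. Expand
$\Tr\,(A\otimes1-1\otimes A)e^{-\beta\bG}$ in the configuration basis, by a
Dyson series around the classical parts. This gives an absolutely convergent
integral, with complex weights, over pairs of periodic trajectories. A pair
carries insertions of quantum parts and of the operators $K$. It also carries
one insertion of $A$, with support $B_\ell(x)$, in one of the two copies.

Divide the time circle into $n$ slabs of length $\tau$, with $A$ at the start
of slab $0$. We call $(y,k)\in\Z^2\times\Z_n$ a cube. It is \emph{quiet} if no
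insertion in slab $k$ meets $B(y)$, the site $y$ is correct in both copies
during that slab, and both labels equal $i$ in case $y$ is on the horizontal
line through $x$. Consider the connected cluster of non-quiet cubes that
contains $(x,0)$. It contains the support of $A$ in slab $0$. Let
$N=\lfloor r/4\rfloor$.

\emph{Clusters with fewer than $N$ cubes contribute zero.} The outer boundary
of such a cluster consists of quiet cubes, and by Lemma \ref{top} it is
connected. Adjacent quiet cubes have the same labels, and the outer boundary
meets the horizontal line through $x$. So both copies have label $i$ on all of
it. Exchange the spins and insertions of the two copies in the hull of the
cluster. The spins match across its boundary, in space and in time. If the
support of a term meets both the hull and its complement in some slab, it lies
in $B(y)$ for a cube $(y,k)$ of the outer boundary. That term is then not
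inserted in the slab, and both copies equal $i$ on its support. So the exchange
preserves the weight, except that the sign attached to $A$ is reversed. It also
preserves the set of quiet cubes. Indeed, if $(y,k)$ is quiet and $B(y)$ is only
partly exchanged, then both copies equal $i$ on $B(y)$. The exchange is thus a
sign reversing involution.

\emph{Larger clusters.} Explore the cluster one cube at a time, in a fixed
order, and stop when $N$ non-quiet cubes have been found. At most $27N$ cubes
are examined, so there are at most $2^{27N}$ histories. Fix one. Let $T_k$ be
the set of quantum parts, in either copy, that meet $B(y)$ for some examined
cube $(y,k)$. Then $\sum_k|T_k|\le CN$. Fix also the subsets $J_k\subset T_k$
of those that are inserted in slab $k$. There are at most $2^{CN}$ choices.
Put $J=\sum_k|J_k|$.

Call an examined cube $(y,k)$ untouched if $B(y)$ meets no member of $J_k$ and,
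when $k=0$, does not meet the support of $A$. The spins on $B(y)$ are then
constant during the slab. So the requirements of the history on the untouched
cubes of slab $k$ are expressed by a diagonal projection $\Pi_k$. It commutes
with the members of $J_k$ and with $\bG_k=\bG-\sum_{t\in T_k}v_t$.

Resum all insertions that are not in $T_k$. Slab $k$ then contributes $\Pi_k$
times the part of the Dyson series around $\bG_k$ in which exactly the members
of $J_k$ occur. By H\"older's inequality its Schatten $n$-norm is at most
$(e^{\tau\eps}-1)^{|J_k|}\|\Pi_ke^{-\tau\bG_k}\|_n$. Moreover,
\[
\|\Pi_ke^{-\tau\bG_k}\|_n^n
\le e^{\beta\eps|T_k|}\Tr_{{\rm ran}\,\Pi_k}e^{-\beta\Pi_k\bG\Pi_k}
\le e^{\beta\eps|T_k|}\,\|\Pi_ke^{-\tau\bG}\|_n^n .
\]
The second inequality is Jensen's, applied in an eigenbasis of
$\Pi_k\bG\Pi_k$. Suppose slab $k$ has $N_k$ untouched non-quiet cubes. Each of
them satisfies the condition of Proposition \ref{peierls} in one of the copies.
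Summing over the choices of copy gives
$\|\Pi_ke^{-\tau\bG}\|_n\le(2\delta)^{N_k}\|e^{-\tau\bG}\|_n$. Also
$\sum_kN_k\ge N-CJ-C(\ell+1)^2$.

Apply H\"older's inequality to the product of the $n$ slabs and divide by
$\Tr e^{-\beta\bG}$. The contribution of our choices is at most
\[
2\|A\|\,e^{C\tau\eps N}(2\tau\eps)^J(2\delta)^{N-CJ-C(\ell+1)^2}
\le C_\ell\|A\|(4\delta)^N ,
\]
since $\eps$ is small in terms of $\delta$ and $\tau_0$. There are at most
$2^{CN}$ choices in all, and $\delta$ is small. \qed

\section{The amount of interface in a box}
\label{amount}

From now on constants may depend on $H$ and $\beta$. They never depend on $L$
or $K$. Let $L$ be a large multiple of 20, let $\rho$ be a Gibbs state in
$\Lambda=B_{4L}(0)$, and let $\mu$ be the distribution of $\s$ in $\rho$.

Let $r_1$ be the largest power of two not exceeding $L/(100a)$. The \emph{top
blocks} are the dyadic squares of side $r_1$ that meet $B_{2L}(0)$. Their number
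is bounded. A \emph{block} is a dyadic subsquare of a top block with side at
least $r_0$, where $r_0$ is a large power of two independent of $L$. A block
$b$ has side $r_b$ and lower left corner $z_b$, and we set
$Q_b=B_{10ar_b}(z_b)$. Put
\be
\theta'=\min(\theta_1/300,\ \kappa/2).
\ee
We call $b$ \emph{$j$-calm} if every line contains at most $\theta'r_b$ sites
of $Q_b$ whose spin is not $j$. It is \emph{calm} if it is $j$-calm for some
stable $j$. We say that $b'$ is \emph{near} $b$ if
\be
r_{b'}\ge r_b/8,\qquad \dist(b,b')\le100a\,r_{b'} .
\ee
The number of blocks of each size that are near a given block is bounded. Let
$\cC=\cC(\s)$ be the smallest set of blocks that contains the top blocks and
every non-calm block near one of its members.

\begin{prop}\label{apriori}
If $r_0$ is large enough, then for any $m$ distinct blocks of side $r$
\be\label{joint}
\mu(\hbox{none of them is calm})\le e^{CL-crm}.
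\ee
Furthermore, $\mu(|\cC|)\le CL$.
\end{prop}

\pf Replace the restriction of a state $\vp$ to $\Lambda$ by a translation
invariant minimizer of the free energy. Subadditivity of entropy gives
\be\label{cut}
F(\vp)\ge\min F+F_\Lambda(\vp)-CL .
\ee
Let $S\subset B_{3L}(0)$, and let $X$ be the constant in (E) times the number
of incorrect sites in $S$. Use (E), and (\ref{lower}) for
$\Lambda\setminus B_{2\ell_0}(S)$. This shows that
$F_\Lambda(\vp)-\vp(X)\ge-CL-C\kappa|S|$, where the constant multiplying
$\kappa$ depends only on $u$. Lemma \ref{agmon} and (\ref{cut}) give
\be\label{sparse}
\mu(\hbox{all sites of }S\hbox{ are incorrect})\le e^{CL}\delta^{|S|}.
\ee

To prove (\ref{joint}) we pass to a fixed fraction of the blocks, for which the
boxes $B_{20ar}(z_b)$ are disjoint. A non-calm block is of one of two kinds:
it is $j$-calm for an unstable $j$, or it is $j$-calm for no label. At the cost
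of a factor $C^m$ and of a further fixed fraction of the blocks, we may assume
that all are of the same kind, with the same $j$ in the first case.

In the first case $m_j(Q_b)\le\kappa|Q_b|/2$ for each block. Take
\[
X=-\lambda_j\sum_b\bigl(m_j(Q_b)-\kappa|Q_b|\bigr).
\]
Use (\ref{field}) in each $Q_b$ and (\ref{lower}) in the rest of $\Lambda$. We
find $F_\Lambda(\vp)-\vp(X)\ge-CL-Crm$. On our event
$X\ge\frac\kappa2\lambda_j\sum_b|Q_b|$, and the last term in (\ref{cap}) is at
most half of this. Since $\lambda_j>0$, the probability is at most
$e^{CL+Crm-cr^2m}$. This suffices when $r_0$ is large.

In the second case we find for each block a set of incorrect sites within
distance $r$ of $Q_b$. If a contour meeting $Q_b$ has at least $r$ sites, take
a connected subset of it with $r$ sites that meets $Q_b$. Otherwise, the sites
of $Q_b$ outside the hulls of the contours meeting $Q_b$ all have the same
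label $j$. This is because a path enters and leaves a hull through sites with
its exterior label. As $b$ is not $j$-calm, some line contains more than
$\theta'r$ sites of $Q_b$ that lie in these hulls. The corresponding contours
meet that line and have total size greater than $\theta'r$. Take their union.
The sum of $\delta^{|S|}$ over all the sets $S$ that can arise for one block is
at most
\[
|Q_b|(C\delta)^r+Cr\,\delta^{\theta'r/2}\exp(Cr\sqrt\delta)\le e^{-r}.
\]
Here $C$ depends only on $a$, and we use that $\delta$ is small and $r_0$ is
large. The sets for different blocks are disjoint, so (\ref{sparse}) gives
(\ref{joint}).

Now take a family of blocks of various sizes, with $m_r$ of side $r$. We may
assume $\sum_{r\ge r_0}r^{-1/2}\le1$, the sum being over powers of two. Then
$\max_r rm_r\ge\sum_r\sqrt r\,m_r$. By (\ref{joint}), the probability that no
block of the family is calm is at most $e^{CL}\prod_b e^{-c\sqrt{r_b}}$.

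If $\cC$ has at least $m$ members besides the top blocks, then $m$ of them form
a forest rooted at the top blocks, each block being near its parent. For large
$r_0$ and every $b$,
\[
\sum_{b'\ {\rm near}\ b}2e^{1-c\sqrt{r_{b'}}}\le\log2 .
\]
By induction on the depth, the sum of $\prod e^{1-c\sqrt{r_{b'}}}$ over all
trees with a given root is then at most 2. (The root is omitted from the
product.) So the probability that $\cC$ has $m$ such members is at most
$Ce^{CL-m}$. Summing over $m$ gives $\mu(|\cC|)\le CL$. \qed

\section{Moving the interfaces}
\label{moving}

Let $\alpha_e$ denote translation by $e$. This section is devoted to the
following estimate.

\begin{theorem}\label{shift}
There is a constant $C$ such that for every KMS state $\omega$, every
self-adjoint local observable $Y$ and each coordinate vector $e$,
\be\label{shiftineq}
\tfrac12\,\omega\bigl(\alpha_e(e^{-Y})+\alpha_{-e}(e^{-Y})\bigr)
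\ge e^{-C-\omega(Y)} .
\ee
\end{theorem}

It is essential that $C$ does not depend on the support of $Y$. By Lemma
\ref{finite} it is enough to prove (\ref{shiftineq}) for a Gibbs state
$\rho=e^{-\beta G}/Z$ in $B_{4L}(0)$, with $Y$ acting in $B_{L/20}(0)$. We take
$e=(1,0)$. The other direction is treated in the same way.

We begin with a general inequality for measurements. Let $f_\eta\ge0$ be
finitely many functions of the spins in $\Lambda$ which commute with $Y$ and
satisfy $\sum_\eta f_\eta^2=1$. We discard those that vanish identically. Put
\[
P_\eta=\rho(f_\eta^2),\qquad \rho_\eta=f_\eta\rho f_\eta/P_\eta,\qquad
\cE=\sum_\eta P_\eta\rho_\eta(G)-\rho(G).
\]
Thus $\cE$ is the energy cost of the measurement. Define
\be
\Phi_\eta=Y-\log f_\eta^2,\qquad Z_\eta=\Tr e^{-\beta G-\Phi_\eta},\qquad
\hat\rho_\eta=e^{-\beta G-\Phi_\eta}/Z_\eta .
\ee
Whenever $\Phi_\eta$ occurs in an exponent, the exponent is compressed to the
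configurations on which $f_\eta>0$.

\begin{lemma}\label{measure}
We have $\sum_\eta Z_\eta\le Z\rho(e^{-Y})$, and
\be\label{ims}
\sum_\eta P_\eta\Bigl[S(\rho_\eta|\hat\rho_\eta)
+\log\frac{P_\eta Z}{Z_\eta}\Bigr]\le\beta\cE+\rho(Y).
\ee
\end{lemma}

\pf The Golden--Thompson inequality gives $Z_\eta\le Z\rho(e^{-Y}f_\eta^2)$.
For (\ref{ims}), apply the monotonicity of relative entropy to the pair
$(\rho,1)$ and the channel $\rho\mapsto\bigoplus_\eta f_\eta\rho f_\eta$. This
gives the entropy gain inequality of \cite{Hol},
\[
\sum_\eta P_\eta\bigl[-S(\rho_\eta)+\log P_\eta-\rho_\eta(\log f_\eta^2)\bigr]
\le-S(\rho).
\]
Now substitute
$S(\rho_\eta|\hat\rho_\eta)=-S(\rho_\eta)+\rho_\eta(\beta G+\Phi_\eta)
+\log Z_\eta$ and $S(\rho)=\beta\rho(G)+\log Z$. \qed

\noindent{\bf The rotation.} Choose a center $z$ within distance $L/10$ of
$(0,L/2)$. Let $\zeta$ move each of the rings $\partial B_t(z)$, $1\le t\le L$,
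counterclockwise by one step, and fix all other sites. The seam $\Sigma$
consists of the two diagonals through $z$ and the four lines containing the
sides of $\partial B_L(z)$. The origin is at distance at least $3L/20$ from
$\Sigma$, and $\zeta$ acts near it as translation by $e$. Therefore
$U^{\pm1}YU^{\mp1}=\alpha_{\pm e}(Y)$. Moreover,
\be\label{seam}
UGU^*-G=V=\sum_{x\in\Sigma\cap B_{2L}(0)}V_x ,
\ee
where $V_x$ acts in $B_3(x)$ and $\|V_x\|\le C$.

We need a simple geometric fact. Let $x\in\Sigma$ and $r\ge r_0$. The number of
sites of $B_{ar+5}(x)$ within distance $r$ of $\Sigma$ is at most an absolute
constant times $ar^2$. So there is an absolute constant $C_0$ such that, for
at least half of the integers $t\in[ar/2,ar]$,
\be\label{ring}
B_{t+5}(x)\setminus B_{t-1}(x)\ \hbox{ has at most $C_0r$ sites within
distance $r$ of $\Sigma$.}
\ee
Fix an integer $a\ge\max(8C_0/\theta,10)$. For each such $t$ the ring
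$\partial B_t(x)$ meets $\Sigma$ and also contains a site at distance greater
than $r$ from it. Hence it contains one at distance exactly $r$. It follows
that
\be\label{many}
B_{ar}(x)\ \hbox{ contains at least $r$ sites at distance exactly $r$ from
$\Sigma$.}
\ee

\noindent{\bf The measurement.} For a block $b$ of side $r$ that meets
$\Sigma$, let
\be
T_b=\bigl\{y\in Q_b:\ \dist(y,\Sigma)\in\{r,r+1,\dots,r+4,2r\}\bigr\}.
\ee
This set is covered by 144 lines and avoids the support of $Y$. Let
$\theta_1<1/2$ be $\theta/a^2$ times a small absolute constant. For $i\in I$
put $t_i=m_i(T_b)/(\theta_1r)$. By (\ref{many}), at most one $t_i$ is less
than one. Let $\vartheta(t)$ be $0$ for $t\le1/2$, $\pi/2$ for $t\ge1$, and
linear in between. A \emph{test} of $b$ has outcomes in $I\cup\{*\}$, with
amplitudes
\be\label{test}
g_b(i|\s)=\cos\vartheta(t_i),\qquad
g_b(*|\s)=\sin\vartheta\bigl(\min_i t_i\bigr).
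\ee
(The last is one if $I$ is empty.) These form a unit vector $g_b(\s)$. Changing
the spins in a plaquette changes it by at most $C/r$, and leaves it unchanged
unless the plaquette meets $T_b$. The outcome $i$ requires
$m_i(T_b)<\theta_1r$. A calm block never gives $*$, since
$144\theta'\le\theta_1/2$.

Declare the top blocks \emph{marked}. As long as there is an untested block,
other than a top block, that meets $\Sigma$ and is near a marked block, test
the first one in some fixed order. Mark it if the outcome is $*$. Let $\eta$ be
the complete record, and $f_\eta$ the product of the corresponding amplitudes.
Then $\sum_\eta f_\eta^2=1$. Define
\be
\chi(\eta)=\sum_{b\ {\rm marked}}\frac1{r_b},\qquad
\bar\chi=\sum_\eta P_\eta\chi(\eta).
\ee

\begin{lemma}\label{cheap}
The center $z$ can be chosen so that $\bar\chi\le C$ and $\cE\le C$.
\end{lemma}

\pf If $f_\eta(\s)>0$, every marked block belongs to $\cC(\s)$. If $z$ is
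chosen uniformly, a given block $b$ meets $\Sigma$ with probability at most
$Cr_b/L$. The law of $\cC$ does not depend on $z$. So the average of $\bar\chi$
is at most $C+C\mu(|\cC|)/L$, which is bounded by Proposition \ref{apriori}.

Only the operators $v_p$ contribute to $\cE$. The measurement multiplies their
matrix elements by $\sum_\eta f_\eta(\s)f_\eta(\s')$. Let $\nu$ run over the
incomplete records, with amplitude $f_\nu$ and next block $b(\nu)$. Telescoping
along the tree of records gives
\[
1-\sum_\eta f_\eta(\s)f_\eta(\s')
=\frac12\sum_\nu f_\nu(\s)f_\nu(\s')\,
\bigl|g_{b(\nu)}(\s)-g_{b(\nu)}(\s')\bigr|^2 .
\]
By positivity of $\rho$,
\[
2f_\nu(\s)f_\nu(\s')\,|\langle\s|\rho|\s'\rangle|
\le f_\nu(\s)^2\mu(\s)+f_\nu(\s')^2\mu(\s').
\]
At most $Cr_b$ plaquettes meet $T_b$, and each contributes a factor
$C/r_b^2$. Therefore
\be\label{energy}
\cE\le C\sum_\eta P_\eta\sum_{b\ {\rm tested}}\frac1{r_b}.
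\ee
Every tested block is near a marked one, and
$\sum_{b'\ {\rm near}\ b}1/r_{b'}\le C/r_b$. So $\cE\le C\bar\chi$. \qed

\noindent{\bf Comparing the two directions.} Fix this $z$ and a record $\eta$.
For $0\le s\le1$ consider the two Hamiltonians
\be
G^1_s=G+sV+\beta^{-1}\Phi_\eta,\qquad
G^2_s=G+sV+\beta^{-1}U\Phi_\eta U^* ,
\ee
each compressed to the configurations where its last term is finite. The scale
on which the record controls the state near a site $y$ is
\be
w(y)=\min_{b\ {\rm marked}}\
\max\Bigl(\frac{r_b}8,\ \frac{\dist(y,b)}{100a}\Bigr).
\ee

\begin{lemma}\label{framed}
Let $x\in\Sigma\cap B_{2L}(0)$ and $w(x)\ge r_0$. Then $G^1_s$ and $G^2_s$ are
both framed at $x$, with the same stable label and the same radius, which is at
least $w(x)/4$.
\end{lemma}

\pf A block $b'$ that meets $\Sigma$ and is not a top block has been tested
exactly when $\min_{b'}w\le r_{b'}$. On a marked block $w\le r_{b'}/8$. Let $r$
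be the power of two with $w(x)\le r<2w(x)$. Then $r\le r_1/8$. Since $w$ has
Lipschitz constant $1/(100a)$, we have $w>0.4r$ on $B_{10ar}(x)$. So the block
$b$ of side $r$ containing $x$ has been tested and is not marked. Let $i$ be its
outcome.

Suppose that a tested block $b'$ has side less than $r$ and that $T_{b'}$ meets
$B_{2ar}(x)$. Then $b'\subset B_{8ar}(x)$. By the lower bound on $w$, it has
side $r/2$ and is not marked. Its outcome is also $i$. To see this, take
$x'\in b'\cap\Sigma$. By (\ref{many}) there are at least $r$ sites in
$B_{ar}(x')$ at distance $r$ from $\Sigma$, and they belong to both $T_b$ and
$T_{b'}$. As $\theta_1<1/2$, two different outcomes would force $f_\eta=0$.
The number of such $b'$ is at most an absolute constant times $a^2$.

Choose $t$ as in (\ref{ring}). Let $R$ consist of the sites of $B_t(x)$ that
are at distance less than $r$ from $\Sigma$ and lie in no $T_{b'}$ with $b'$
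tested. Then $B_{r/2-1}(x)\subset R$, and $\Phi_\eta$ acts outside $R$. A site
of $B_5(R)\setminus R$ lies in $T_b$, or in one of the sets $T_{b'}$ just
discussed, or among the $C_0r$ sites of (\ref{ring}). The total number of these
sites is at most an absolute constant times $a^3r$, and this fixes $M$.

Where $f_\eta>0$, the sites of the first two kinds include at most $\theta r/8$
whose spin is not $i$, by the choice of $\theta_1$. The sites of the third kind
are at distance at least $ar/2$ from $x$, and $C_0r\le\theta ar/8$. Thus
(\ref{frame}) holds for $G^1_s$ and $R$, with radius $r/4$. The map $\zeta$
moves sites by at most one, so $(\zeta R)^+\subset\zeta(B_5(R)\setminus R)$.
The same counts then give (\ref{frame}) for $G^2_s$ and $\zeta R$. \qed

Let $\rho^1_s$ and $\rho^2_s$ be the two Gibbs states. Lemma \ref{framed} and
Proposition \ref{mixing} show that
$|\rho^1_s(V_x)-\rho^2_s(V_x)|\le Ce^{-cw(x)}$. When $w(x)<r_0$ this bound is
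trivial. Since $\Sigma$ is a union of six lines,
\[
\sum_{x\in\Sigma}\exp\Bigl[-c\max\Bigl(\frac{r_b}8,
\frac{\dist(x,b)}{100a}\Bigr)\Bigr]\le\frac C{r_b}
\]
for each block $b$. Summing over the marked blocks gives
\be\label{diff}
|\rho^1_s(V)-\rho^2_s(V)|\le C\chi(\eta).
\ee

Let $Z^\pm_\eta=\Tr\exp(-\beta G-U^{\pm1}\Phi_\eta U^{\mp1})$. By (\ref{seam}),
as $s$ goes from 0 to 1 the partition function of $G^1_s$ goes from $Z_\eta$
to $Z^-_\eta$, and that of $G^2_s$ goes from $Z^+_\eta$ to $Z_\eta$. Hence
\[
\log\frac{Z^+_\eta Z^-_\eta}{Z_\eta^2}
=-\beta\int_0^1\bigl[\rho^1_s(V)-\rho^2_s(V)\bigr]\,ds\ \ge\ -C\chi(\eta).
\]
In particular $(Z^+_\eta+Z^-_\eta)/2\ge Z_\eta e^{-C\chi(\eta)}$. Sum over
$\eta$. On the left we use the first part of Lemma \ref{measure}, for the
rotated measurements and the observables $\alpha_{\pm e}(Y)$. On the right we
use Jensen's inequality and (\ref{ims}). The result is
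\[
\tfrac12\,\rho\bigl(\alpha_e(e^{-Y})+\alpha_{-e}(e^{-Y})\bigr)
\ge\sum_\eta\frac{Z_\eta}Z\,e^{-C\chi(\eta)}
\ge\exp\bigl(-\beta\cE-\rho(Y)-C\bar\chi\bigr).
\]
By Lemma \ref{cheap}, this proves Theorem \ref{shift}. \qed

\section{Classification of the KMS states}
\label{phases}

We can now prove Theorem \ref{main}. We first show that every KMS state is
translation invariant. By the Krein--Milman theorem it suffices to consider an
extremal state $\omega$. Suppose that $\omega\circ\alpha_e\ne\omega$ for a
coordinate vector $e$. Then $\omega$ is disjoint from both
$\omega\circ\alpha_{\pm e}$, so it is at norm distance 2 from their average
$\omega'$. For any $t>0$ there is therefore a local observable $0\le Q\le1$
with $\omega(Q)\ge1-t$ and $\omega'(Q)\le t$. Take $Y=\lambda(1-Q)$ in Theorem
\ref{shift}, with $\lambda>0$. Since $e^{-Y}\le e^{-\lambda}+Q$, we obtain
\[
e^{-\lambda}+t\ge e^{-C-\lambda t}.
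\]
Letting $t\to0$ and then $\lambda\to\infty$ gives a contradiction.

Next we construct the phases. For $i\in I$, take any sequence of Hamiltonians
with $s=0$ that are framed at the origin with label $i$ and radius tending to
infinity. For example, one can fix the spins around $B_r(0)$ to be $i$. By
Proposition \ref{mixing} their Gibbs states converge to a state $\omega_i$ that
does not depend on the sequence. It is KMS, and hence translation invariant.
Proposition \ref{peierls} with $S=\{0\}$ gives
$\omega_i(\s_0\ne i)\le\delta\le1/10$.

Finally, let $\omega$ be any KMS state, and fix a power of two $r\ge r_0$. Let
$N$ be the number of blocks of side $r$, which is of order $L^2/r^2$. By
(\ref{joint}), the probability that at least $m$ of them are not calm is at
most $2^Ne^{CL-crm}$. So the expected number of non-calm blocks is at most
$C(N+L)/r$. By Lemma \ref{finite} this also holds in $\omega$. Divide by $N$,
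use translation invariance, and let $L\to\infty$. We find that a given block of
side $r$ fails to be calm in $\omega$ with probability at most $C/r$.

Approximate $\omega$ by a Gibbs state $\rho$ in a much larger box. Perform the
single test (\ref{test}), now with $t_i=m_i(T)/(\theta r)$ and
$T=B_{r+3}(0)\setminus B_r(0)$. This set is covered by twelve lines, so the
outcome is not $*$ when the block of side $r$ with corner at the origin is
calm. Hence $P_*\le C/r$. The argument for (\ref{energy}) gives $\cE\le C/r$.
Apply Lemma \ref{measure} with $Y=0$. Since $\sum_\eta Z_\eta\le Z$, the
logarithms in (\ref{ims}) have nonnegative average, and so
\[
\sum_\eta P_\eta\,S(\rho_\eta|\hat\rho_\eta)\le C/r .
\]
For $i\in I$, the Hamiltonian of $\hat\rho_i$ is framed at the origin with
label $i$ and radius $r$. (We may take $M\ge30$.) A local observable $A$
commutes with the measurement once $r$ is large, so
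$\rho(A)=\sum_\eta P_\eta\rho_\eta(A)$. Pinsker's inequality and Proposition
\ref{mixing} now give
\[
\Bigl|\rho(A)-\sum_{i\in I}P_i\,\omega_i(A)\Bigr|\le C_A\,r^{-1/2}.
\]
Let $\rho$ tend to $\omega$, and then let $r\to\infty$, along subsequences on
which the $P_i$ converge. We conclude that $\omega$ is a convex combination of
the $\omega_i$. Since KMS states exist, $I$ is not empty. This completes the
proof of Theorem \ref{main}. \qed

\end{document}
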